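# Kobayashi's conjectures for the general quintic threefold

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

Let $X$ be a projective $n$-fold with a nowhere vanishing holomorphic $n$-form $\Omega$. Write $d_X$ for its Kobayashi pseudodistance, $\mathbb D_R=\{|z|<R\}$ and $\mathbb D=\mathbb D_1$. The Kobayashi–Eisenman pseudovolume is
$$\Psi_X(x)=\inf\{|\mathrm{Jac}\,\varphi(0)|^{-2}:\ \varphi:\mathbb D^n\to X\text{ holomorphic},\ \varphi(0)=x\}\cdot|\Omega|^2,$$
where $\varphi^*\Omega=\mathrm{Jac}\,\varphi\;dz_1\wedge\dots\wedge dz_n$.

Kobayashi's conjectures predict that $d_X$ vanishes and that $\Psi_X$ vanishes generically (see [Ko], [V1]). Campana [Ca] conjectures that $X$ contains a dense entire curve. The quintic threefold is the basic test case.

**Previous results.**

- Both vanishing statements hold for projective K3 surfaces, which are covered by elliptic curves (Green–Griffiths, Bogomolov–Mumford, Mori–Mukai).
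- One has $d_X\equiv0$ for all K3 surfaces and many hyperkähler manifolds (Kamenova–Lu–Verbitsky, Kamenova–Lehn).
- Dense entire curves exist on elliptic and Kummer K3 surfaces (Buzzard–Lu, [AF]) and on rationally connected manifolds (Campana–Winkelmann).
- The general quintic contains rational curves of high degree (Clemens, Katz). Voisin [V2] proved the vanishing on quintics of a modified pseudovolume that is at most $\Psi_X$.
- The classical approach through covering families is not expected to work for quintics. The very general quintic is not swept out by abelian surfaces (Voisin), and Clemens' conjecture implies that it is not covered by elliptic curves (see [V1]).

To my knowledge, all three conjectures were open for the general quintic, as was the existence of even a Zariski dense entire curve on it. This account and the references are from memory.

**Theorem.** *There is a nonempty Zariski open set of smooth quintics $X\subset\mathbb P^4$ with the following properties.*

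*(a) Every holomorphic map $\mathbb D\to X$ is a locally uniform limit of entire curves $\mathbb C\to X$.*

*(b) Some entire curve is dense in $X$ for the Euclidean topology. In particular $d_X\equiv0$.*

*(c) $\Psi_X$ vanishes at every point of $X$.*

The theorem includes quintics defined over $\mathbb Q$. I do not claim it for every smooth quintic.

**The idea taken from Huynh–Xie.** The curve in [HX], which builds on an example of da Costa, follows the universal cover of an elliptic curve. At chosen points of the cover its normal coordinate is given a simple pole, and there it makes an excursion along a transverse rational curve. The key freedom is that a pole can be planted at one lift of a point without being planted at the other lifts.

I use this mechanism, though none of their estimates. A general quintic has a one-parameter family of nodal elliptic plane sections (§2). The universal cover of a neighbourhood of one of them can be partially compactified so that the elliptic curve unrolls to a rational curve (§3). We plant one pole at one lift of a node, with the excursion running along the unrolled second branch. This gives a two-parameter family of maps $\mathbb C^*\to X$, and three different lifts give three independent directions (§4). An approximation argument then spreads this flexibility over $X$ (§§5–6).

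**Quoted tools.** Besides classical theorems, I use the following.

**(T1)** [DF, Theorem 1.1]. Suppose a connected complex manifold $Y$ has a smooth exhaustion whose Levi form has at least two positive eigenvalues everywhere. Then any map to $Y$ holomorphic near $\overline{\mathbb D}$ is a locally uniform limit on $\mathbb D$ of proper holomorphic maps $\mathbb D\to Y$ with the same value at $0$.

**(T2)** [F2]. Let $K\subset\mathbb C$ be compact with connected complement. A continuous map from $K$ to a complex manifold, holomorphic in the interior, is a uniform limit of maps holomorphic near $K$.

**(T3)** If $\Lambda$ is a compact local complete intersection in a complex manifold and $H^1(N_\Lambda)=0$, the Douady space is smooth at $[\Lambda]$ with tangent space $H^0(N_\Lambda)$. If $\Lambda=\ell_1\cup\ell_2$ consists of two smooth curves meeting in one node, then $N_\Lambda|_{\ell_1}$ is obtained from $N_{\ell_1}$ by allowing a simple pole at the node in the direction of $\ell_2$ [GHS, §2].

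**(T4)** If $f$ is a map to an $n$-fold $X$, holomorphic near $\overline{\mathbb D}$, it has a *thickening*. This is a holomorphic map $F:\mathbb D_{1+\epsilon}\times\mathbb B\to X$, with $\mathbb B\subset\mathbb C^n$ a polydisc, such that $F(z,0)=f(z)$ and each $F(z,\cdot)$ is injective. It follows from Siu's Stein neighbourhood theorem applied to the graph; see [F1].

## 2. Elliptic plane sections

**Proposition 1.** *For $X$ in a nonempty Zariski open set of smooth quintics, there are a plane $\Pi$, a proper holomorphic submersion $t:Z\to\Delta$ onto a disc with fibres of genus one, and a holomorphic immersion $\iota:Z\to X$ such that, with $E=t^{-1}(0)$:*

1. *$\iota(E)=C:=X\cap\Pi$.*
2. *The normal bundle $N$ of $\iota|_E$ has $h^0(N)=1$.*
3. *There are $e_1,e_2\in E$ with $\iota(e_1)=\iota(e_2)$ and $d\iota(T_{e_i}E)\not\subset d\iota(T_{e_j}Z)$ for $i\ne j$.*

*Proof.* Consider pairs $(X,\Pi)$ with $X$ smooth and $C$ an irreducible plane quintic whose singularities are exactly five nodes $o_1,\dots,o_5$. The normalization $\nu:E\to C$ has genus one. Write
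$$\Pi=\{x_3=x_4=0\},\qquad X=\{f(x_0,x_1,x_2)+x_3A+x_4B=0\}.$$
Fix vectors representing the $o_i$, and put $(A_i,B_i)=(A(o_i),B(o_i))$. These pairs are nonzero because $X$ is smooth.

The map $N\to\nu^*N_{\Pi/\mathbb P^4}=\mathcal O_E(1)^{\oplus2}$ is generically an isomorphism. Its image lies in the subsheaf of pairs $(\sigma_3,\sigma_4)$ satisfying
$$A_i\sigma_3+B_i\sigma_4=0\quad\text{at both points over }o_i,\qquad i=1,\dots,5.\tag{1}$$
Both $N$ and this subsheaf have degree $0$, so they coincide.

On the six-dimensional space of pairs of linear forms, (1) imposes five conditions. So it has a nonzero solution $(l_3,l_4)$. Call $(X,\Pi)$ *good* if $h^0(N)=1$ and $l_3,l_4$ have no common zero on $C$.

*Good pairs exist.* Fix $C$, for instance a general projection of an elliptic normal quintic. Take general quartics $A,B$. Then the values $(A_i,B_i)$ are general. The hypersurface $X$ is smooth along $C$ by inspection, and elsewhere by Bertini.

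Let $\delta:H^0(\mathcal O_E(1))\to\mathbb C^5$ record the difference of the two values over each node. Its kernel consists of the linear forms, so its image $\mathcal J$ has dimension two. Since $\mathcal O_E(1)$ is very ample, no coordinate vanishes identically on $\mathcal J$. The coordinates therefore define five points of $\mathbb P(\mathcal J^*)$.

Since $\omega_C=\mathcal O_C(2)$, the residue theorem gives $\sum_i c_i\,l(o_i)\,\delta(\sigma)_i=0$ for every linear form $l$, with constants $c_i\neq0$. Hence no vector of $\mathcal J$ has exactly one nonzero coordinate.

Let $(\sigma_3,\sigma_4)$ satisfy (1), so that $A_i\delta(\sigma_3)_i+B_i\delta(\sigma_4)_i=0$ for all $i$.

- If $\delta\sigma_3,\delta\sigma_4$ were independent, the five general points $[A_i:B_i]$ would be projectively equivalent to the fixed five points of $\mathbb P(\mathcal J^*)$. This is impossible.
- If they spanned a line, its generator would have only one nonzero coordinate, since the $[A_i:B_i]$ are distinct. This is also impossible.

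So $\sigma_3,\sigma_4$ are linear forms.

It remains to show that the linear solutions of (1) form a line whose generator has no zero on $C$. This is an open condition on the $(A_i,B_i)$, so one example suffices. No three nodes are collinear, by Bézout, so the nodes lie on a unique conic. Choose coordinates with $[1:0:0]$ on neither $C$ nor that conic, and take $(A_i,B_i)=(x_2(o_i),-x_1(o_i))$. For a solution, the conic $x_2l_3-x_1l_4$ vanishes at the nodes and at $[1:0:0]$, so it is zero. Thus $(l_3,l_4)$ is a multiple of $(x_1,x_2)$, as required.

*Deforming a good pair.* Near a good pair, the node $o_i$ persists exactly when the nearby critical value of the local equation of the plane section vanishes. The derivatives of these five critical values with respect to the plane are the forms $A_il_3(o_i)+B_il_4(o_i)$. They are independent because $h^0(N)=1$.

So the locus of five-nodal pairs is smooth near a good pair, and it submerses onto the space of quintics with one-dimensional fibres. By the Morse lemma with parameters, its curves can be normalized simultaneously. Nearby pairs on it are good, by semicontinuity. The set of quintics with a good plane is constructible and has Euclidean interior, so it contains a nonempty Zariski open set.

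For such an $X$, let $Z$ be the simultaneous normalization of the one-parameter family. The derivative of $\iota$ in the $t$-direction projects to $(l_3,l_4)$ in $N_{\Pi/\mathbb P^4}$, which is nowhere zero on $C$. Hence $\iota$ is an immersion after shrinking $\Delta$, and
$$d\iota(T_eZ)\cap T\Pi=d\iota(T_eE)\qquad(e\in E).$$
Applied to the two points over a node, this gives (3). ∎

Fix such an $X$. Extend $\iota$ to a local diffeomorphism $\iota:V\to X$, where $V$ is a disc bundle in the normal bundle of $Z$. Give $V$ the pulled-back complex structure. Then $Z$ is a smooth hypersurface of $V$ and $\pi_1(V)=\pi_1(E)\cong\mathbb Z^2$. By adjunction $N_{Z/V}=K_Z$, which is trivial for a smooth genus one fibration over a disc. By (2), the sequence
$$0\to N_{E/Z}\cong\mathcal O_E\to N\to N_{Z/V}|_E\cong\mathcal O_E\to0\tag{2}$$
does not split.

## 3. Unrolling the elliptic curve to a rational curve

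Let $\gamma=(n,m)\in\mathbb Z^2$ act on $\mathbb C^3$ by
$$g_\gamma(P,Q,y)=(P+ny,\ Q+my,\ y).$$

**Proposition 2.** *There are a polydisc $M\subset\mathbb C^3$ about $0$ and a smooth complex curve $\Gamma\subset D:=M\cap\{y=0\}$ through $0$ with the following property. Let $\beta:\hat M\to M$ be the blow-up of $\Gamma$. Let $\hat Z$ be the exceptional divisor, $\hat D$ the strict transform of $D$, and $\ell=\beta^{-1}(0)\cong\mathbb P^1$. Then $M$ and $\hat M$ carry new complex structures such that:*

1. *They agree with the standard ones at all points of $D$ and $\beta^{-1}(D)$, and $\beta$ is holomorphic.*
2. *There is a local biholomorphism $\pi:\hat M\setminus\hat D\to V$. It maps $\hat Z\setminus\hat D$ into $Z$ and restricts to the universal covering $\ell\setminus\hat D\cong\mathbb C\to E$.*
3. *On $M\setminus D\subset\hat M$ we have $\pi\circ g_\gamma=\pi$ wherever both sides are defined.*

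*Proof.* **Step 1: formal functions.** This step is in the spirit of Ueda's theory of neighbourhoods of curves.

Let $I$ be the ideal sheaf of $Z$ and $\hat I$ its formal completion along $Z$. Let $y_0$ generate $I/I^2$, and let $\theta$ generate $R^1t_*\mathcal O_Z$. Then
$$H^0(I^k/I^{k+1})=\mathcal O(\Delta)\,y_0^k,\qquad H^1(I^k/I^{k+1})=\mathcal O(\Delta)\,\theta y_0^k.$$

Cover $Z$ by simply connected product charts $V_i$, with local lifts $t_i,y_i$ of $t,y_0$. Let $a\theta y_0$ and $b\theta y_0^2$ be the classes of the cocycles $t_i-t_j$ and $y_i-y_j$. By Taylor's formula, the coboundary of $h(t_i)y_i^k$ has leading class
$$(ah'+kbh)\,\theta y_0^{k+1}.\tag{3}$$
The number $a(0)$ is the obstruction to lifting $dt$ to a section of $N^*$. It is nonzero because the sequence (2) does not split. Shrink $\Delta$ so that $a$ has no zeros.

*Claim.* For $k\ge0$, every Čech 1-cocycle in $\hat I^{k+1}$ is the coboundary of a cochain in $\hat I^k$ with leading term $h(t)y_0^k$, where $h(0)=0$.

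To see this, solve a linear differential equation on $\Delta$, with $h(0)=0$, to make (3) equal to the leading class of the cocycle. Subtract the coboundary of $h(t_i)y_i^k$ and of a suitable cochain in $\hat I^{k+1}$. What remains is a cocycle in $\hat I^{k+2}$. Now iterate. The corrections converge $I$-adically, which proves the claim.

Apply the claim with $k=1$ to $y_i-y_j$, and subtract the resulting cochain from $(y_i)$. This gives a global formal function $y$ with leading term $(1-h)y_0$. After shrinking $\Delta$, it generates $\hat I$.

Let $\tilde V\supset\tilde Z\supset\tilde E$ be the universal covers. On the preimage of $V_i$ choose a locally constant integer function $n_i$ with $n_i\circ\gamma=n_i+n$ for $\gamma=(n,m)$. The claim with $k=0$ gives $P_j-P_i=(n_i-n_j)y$. So $P=P_i+n_iy$ is a formal function along $\tilde Z$. Construct $Q$ in the same way using $m$. Then
$$P\circ\gamma=P+ny,\qquad Q\circ\gamma=Q+my,\qquad y\circ\gamma=y.\tag{4}$$

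On $\tilde Z$ we have $P=p(t)$ and $Q=q(t)$, with $p(0)=q(0)=0$. The map $H^1(E,\mathbb R)\to H^1(E,\mathcal O)$ is injective, so (3) gives $p'(0)\neq0$. Define the holomorphic germ $T=q\circ p^{-1}$, and put $\tau=T'(0)$.

**Step 2: smooth coordinates.** Call a smooth function *formally holomorphic* if its $\bar\partial$ vanishes to infinite order along $Z$, or along $\tilde Z$ on the cover.

By Borel's lemma and a partition of unity $(\chi_i)$, realize $y$ as such a function. Realize the $P_i$ likewise and set $P=\sum\chi_i(P_i+n_iy)$. Do the same for $Q$. Then (4) holds exactly for these smooth functions.

The function $Q-T(P)$ vanishes on $\tilde Z$. Therefore
$$U=\frac{Q-T(P)}{y}$$
is smooth and formally holomorphic near $\tilde E$. Indeed, the Taylor series can be divided, and a flat function divided by $y$ is flat.

Put $\Theta=(P,U,y)$. Near $\tilde E$ we have $\Theta\circ\gamma=\hat g_\gamma\circ\Theta$, where
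$$\hat g_\gamma(P,U,y)=\Big(P+ny,\ \ U+m-n\int_0^1T'(P+sny)\,ds,\ \ y\Big).\tag{5}$$
In particular, $dU|_{\tilde E}$ descends to a holomorphic 1-form on $E$ with periods $m-n\tau$. This form is nonzero. Hence $\tau\notin\mathbb R$ and $U:\tilde E\to\mathbb C$ is an isomorphism. Since $p'(0)\ne0$, the map $\Theta$ is a diffeomorphism near each compact subset of $\tilde E$.

For small $\epsilon$, invert $\Theta$ near the closure of the box
$$\mathcal B=\{|P|<\epsilon,\ |U|<L,\ |y|<\epsilon\},\qquad L=1+|\tau|,$$
and project to $V$. This gives a local diffeomorphism $\pi_0$. The pulled-back complex structure $\pi_0^*J_V$ agrees with the standard structure $J_{st}$ to infinite order along $y=0$.

We may assume $|T'-\tau|<|\mathrm{Im}\,\tau|/2$ on $|P|\le\epsilon$. If $w$ and $\hat g_\gamma w$ both lie in $\mathcal B$, then (5) confines $\gamma$ to a finite set independent of $\epsilon$. Use the injectivity of $\Theta$ near a compact subset of $\tilde E$ containing the corresponding translates of $\{|U|\le L\}$. After decreasing $\epsilon$, we get
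$$\pi_0(\hat g_\gamma w)=\pi_0(w)\quad\text{whenever }w,\ \hat g_\gamma w\in\mathcal B.\tag{6}$$

**Step 3: the map $\pi$.** Now regard $P,Q,y$ as coordinates on $\mathbb C^3$. Let $M$ have radius $\eta\ll\epsilon$, and let $\Gamma=\{y=0,\ Q=T(P)\}$. Then $\hat M\setminus\hat D$ is the chart in which
$$\beta(P,U,y)=(P,\ T(P)+Uy,\ y),$$
and $\hat g_\gamma$ lifts $g_\gamma$.

Every point of this chart is moved into $\mathcal B$ by some $\hat g_\gamma$. Suppose first that $y=|y|\zeta\neq0$, and consider
$$Q+\mu\zeta=T(P+\lambda\zeta),\qquad(\lambda,\mu)\in\mathbb R^2.$$
The linearization at the origin is $(\lambda,\mu)\mapsto\zeta(\mu-\tau\lambda)$, which is invertible uniformly in $\zeta$. So there is a solution of size $O(\eta)$. Let $n,m$ be integers nearest to $\lambda/|y|$ and $\mu/|y|$. Then
$$|P+ny|=O(\eta),\qquad |Q+my-T(P+ny)|<L|y|,\qquad |\gamma|=O(1/|y|).$$
If $y=0$, round the real solution $(n,m)$ of $U+m-nT'(P)=0$ instead.

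Define $\pi=\pi_0\circ\hat g_\gamma$ for any such $\gamma$. By (6), this is a well-defined local diffeomorphism with the mapping and invariance properties stated in the proposition.

**Step 4: extending the complex structure.** Put $J=\pi^*J_V$ on $M\setminus D$. Locally,
$$J-J_{st}=(\beta^{-1}\circ g_\gamma)^*(\pi_0^*J_V-J_{st}),\qquad|\gamma|=O(1/|y|).$$
The map $\beta^{-1}\circ g_\gamma$ preserves $y$ and has Jacobian determinant $1/y$. Its derivatives of each order are bounded by a fixed power of $1/|y|$, uniformly for these $\gamma$. The tensor being pulled back is flat along $y=0$. Hence every derivative of $J-J_{st}$ is $O(|y|^k)$ for every $k$.

So $J$ extends smoothly to $M$, with $J=J_{st}$ along $D$. Its Nijenhuis tensor vanishes by continuity, so it is a complex structure by the Newlander–Nirenberg theorem.

The same argument applies on $\hat M$. The second chart is given by $Q=T(P)+s$, $y=sv$. The Jacobians of $\beta$ in the two charts are $y$ and $s$, and both divide $y$. Thus $\beta^*J-J_{st}$ extends as a smooth tensor that is flat along $\beta^{-1}(D)$. Finally, $\beta$ and $\pi$ are holomorphic off $\beta^{-1}(D)$ by construction, and so throughout their domains by continuity. ∎

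## 4. Planting one pole

A *strip* at $x\in X$ is a holomorphic map $\varphi:\mathbb C\times\mathbb D^2\to X$ that sends $0$ to $x$ and is locally biholomorphic there. Its *direction* is its derivative at $0$ along $\mathbb C$. Let $W$ be the set of points at which the directions of strips span the tangent space.

**Proposition 3.** *The curve $C$ has an open neighbourhood $\mathcal U\subset X$ such that $\mathcal U\setminus W$ lies in a countable union of locally closed complex submanifolds of dimension at most two.*

*Proof.* Use the new complex structures, and write $\varpi=\iota\circ\pi$.

*Joining two copies of $\ell$.* Choose one lift $a_i\in\ell\setminus\hat D$ of each $e_i$. Take a small ball $O$ around the node $\iota(e_1)$, and inverse branches of $\varpi$ near $\overline O$ mapping $O$ onto neighbourhoods $O_i$ of $a_i$. The two curves $\varpi(\ell\cap\overline{O_i})$ meet only at the node. So for sufficiently thin neighbourhoods $Y_1,Y_2$ of $\ell$,
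$$\varpi(Y_1\cap O_1)\cap\varpi(Y_2\cap O_2)\Subset O.$$
Glue disjoint copies of $Y_1$ and $Y_2$ along this open set. Relative compactness makes the graph of the gluing closed, so the result is a Hausdorff complex threefold $Y$.

It contains a nodal curve $\Lambda=\ell_1\cup\ell_2$ and two disjoint divisors $D_1,D_2$ coming from $\hat D$. Each $D_i$ meets $\Lambda$ transversally in one point. The map $\varpi$ induces a local biholomorphism $Y\setminus(D_1\cup D_2)\to X$.

*Smoothing the node.* We have $N_{\ell/\hat Z}=\mathcal O$ and $N_{\hat Z/\hat M}|_\ell=\mathcal O(-1)$, since the new complex structure does not change degrees. By Proposition 1(3), each component of $\Lambda$ is transverse at the node to the copy of $\hat Z$ containing the other. So (T3) gives
$$0\to\mathcal O\to N_\Lambda|_{\ell_i}\to\mathcal O(-1)(a_i)\cong\mathcal O\to0.$$
Thus $N_\Lambda$ is trivial on both components, and hence on $\Lambda$. In particular, $H^1(N_\Lambda)=0$ and $h^0(N_\Lambda)=2$.

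Let $\mathcal C\to S$ be the universal deformation over a small bidisc $S$. Locally, $\mathcal C\subset Y\times S$ is cut out by two equations. Their derivative in the $S$-variables is the evaluation map from $H^0(N_\Lambda)$ to a fibre of $N_\Lambda$, which is invertible. So $\mathcal C\to Y$ is locally biholomorphic along $\Lambda$, including at the node. After shrinking $S$, it is an open embedding.

We obtain a proper flat map $H:Y'\to S$ from a neighbourhood $Y'$ of $\Lambda$, with central fibre $\Lambda$. After shrinking again, its fibres are connected of arithmetic genus zero, and $D_1,D_2$ are sections. By the theorems of Remmert and Sard, its critical values form a proper analytic subset $S_0\subset S$.

Locally over $S\setminus S_0$, the family is $\mathbb P^1\times\mathbb D^2$ with the two sections at $0$ and $\infty$. Remove them, and compose the map to $X$ with the exponential $\mathbb C\to\mathbb C^*$. Thus every point of a smooth fibre outside $D_1\cup D_2$ gives a strip in $X$ in the direction of that fibre.

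*Changing the lift.* Restrict $H$ to a neighbourhood of $\ell_1$ in $Y_1\subset\hat M$. It is constant on the compact connected fibres of $\beta$. So $H=\bar H\circ\beta$ with $\bar H$ continuous near $0\in M$. By Riemann's extension theorem across $D$, the map $\bar H$ is holomorphic.

Since $H$ has rank two at a general point of $\ell_1$, the differential $d\bar H(0)$ has rank two. Its kernel contains $d\beta(T_{a_1}\ell_2)$. This line has nonzero $y$-component, because $\ell_2$ is transverse to $\hat Z$. Hence
$$\ker d\bar H(0)=\mathbb C\cdot(\xi_1,\xi_2,1)$$
for some $\xi_1,\xi_2$. To first order, the fibres are therefore $y=c/(U-U(a_1))$, which is the planted pole.

Each $g_\gamma$ fixes $0$ and is holomorphic near $0$, by Proposition 2(3) and continuity. Moreover
$$\ker d(\bar H\circ g_\gamma)(0)=\mathbb C\cdot(\xi_1-n,\ \xi_2-m,\ 1).$$
For $\gamma=(0,0),(1,0),(0,1)$ these three lines are independent. The three kernels remain independent on a small neighbourhood $M'$ of $0$.

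Let $\Sigma\subset M'$ be the union of $D\cap M'$ and the three sets $(\bar H\circ g_\gamma)^{-1}(S_0)$. It is a proper analytic subset. For $w\in M'\setminus\Sigma$, the fibres through the three points $g_\gamma w$ give strips at the same point $\varpi(g_\gamma w)=\varpi(w)$. Their directions are the images under $d\varpi_w$ of the three kernels. Hence $\varpi(w)\in W$.

Take $\mathcal U=\varpi(\beta^{-1}(M')\setminus\hat D)$. It is open, it contains $C$, and $\mathcal U\setminus W\subset\varpi(\beta^{-1}(\Sigma)\setminus\hat D)$. ∎

## 5. Extending discs whose boundary lies in $W$

This section adapts the tubes-of-lines method of Alarcón and Forstnerič [AF] and Forstnerič's gluing of sprays [F1]. Here strips are needed only along the boundary of the disc.

Let $\mathbb B$ denote a polydisc centred at $0$. For $G\subset\mathbb C$ open, call a holomorphic map $F:G\times\mathbb B\to X$ *extendable* if the following holds. For every compact $K\subset G$, every $s<1$ and every large $R$, the map $F$ is a uniform limit on $K\times s\mathbb B$ of holomorphic maps $\mathbb D_R\times s\mathbb B\to X$.

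If $F$ is extendable and $p$ is a polynomial, then $F(p(z),w)$ is extendable on $p^{-1}(G)\times\mathbb B$. For $S\subset\mathbb C$, write $S_\eta$ for its open $\eta$-neighbourhood.

**Lemma 4 (gluing).** *Let $A,B\subset\mathbb C$ be bounded open sets with $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Write $w=(u,v)\in\mathbb B$, where $v\in\mathbb C^3$ and $u$ may be absent. Let $F(z,w)\in X$ be holomorphic for $z$ near $\overline A$, and injective in $v$ for $z$ near $\overline{A\cap B}$. Let holomorphic maps $G_k:B\times\mathbb B\to X$ converge to $F$ uniformly on $(A\cap B)\times s\mathbb B$ for all $s<1$.*

*Then for each $s<1$ and large $k$ there are holomorphic maps $\alpha_k:A\times s\mathbb B\to\mathbb B$ and $\beta_k:B\times s\mathbb B\to\mathbb B$, converging uniformly to $w$, such that $F(z,\alpha_k)=G_k(z,\beta_k)$ over $A\cap B$.*

*Proof.* Fix $s<s'<1$. Near $\overline{A\cap B}$, the map $(z,u,v)\mapsto(z,u,F)$ is an open embedding. So for large $k$ we can write $G_k(z,w)=F(z,w+c_k(z,w))$ on $(A\cap B)\times s'\mathbb B$, with $c_k$ holomorphic and tending uniformly to $0$.

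Choose a smooth function $\chi$ equal to $0$ near $\overline{A\setminus B}$ and to $1$ near $\overline{B\setminus A}$. For bounded holomorphic $h$ on $(A\cap B)\times s\mathbb B$, let $\mathcal Kh$ be the Cauchy transform in $z$ of $h\,\partial\chi/\partial\bar z$, extended by zero. Then
$$\mathcal L_Ah=\chi h-\mathcal Kh,\qquad\mathcal L_Bh=(\chi-1)h-\mathcal Kh$$
are holomorphic over $A$ and $B$ respectively. These operators are bounded in the sup norm, and $\mathcal L_Ah-\mathcal L_Bh=h$.

By the Cauchy estimates, $h\mapsto c_k(z,w+\mathcal L_Bh)$ is a contraction of a small ball for large $k$. Its fixed point $h_k$ tends to $0$. Take $\alpha_k=w+\mathcal L_Ah_k$ and $\beta_k=w+\mathcal L_Bh_k$. ∎

**Lemma 5.** *Each $x\in W$ has a neighbourhood $O_x$ such that every holomorphic map $\mathbb D\times\mathbb B\to O_x$ is extendable.*

*Proof.* Take three strips $\varphi_j$ at $x$ with independent directions, and a neighbourhood $O$ of $x$ on which they have local inverses. Put
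$$\Phi^j_c(v)=\varphi_j\big(\varphi_j^{-1}(v)+(c,0)\big),\qquad v\in O.$$
This is defined for all $c\in\mathbb C$.

Choose $\epsilon>0$ and a coordinate polydisc $\mathbb B'$ centred at $x$ with two properties. First, for $c\in\mathbb D_\epsilon^3$ the compositions $\Phi^j_{c_j}\circ\dots\circ\Phi^1_{c_1}$ map $\mathbb B'$ injectively into $O$. Second, $c\mapsto\Phi^3_{c_3}\Phi^2_{c_2}\Phi^1_{c_1}(x)$ maps $\mathbb D_\epsilon^3$ biholomorphically onto a neighbourhood $O_x$ of $x$.

A map into $O_x$ is then given by holomorphic functions $c_j(z,u)$. We show by induction on $j$ that
$$F_j(z,u,v)=\Phi^j_{c_j(z,u)}\circ\dots\circ\Phi^1_{c_1(z,u)}(v)$$
is extendable on $\mathbb D\times\mathbb B\times\mathbb B'$. Taking $j=3$ and $v=x$ then proves the lemma. The case $F_0=v$ is trivial.

Fix $K=\overline{\mathbb D}_r$ with $r<1$, and fix $R>1$. Below we shrink the parameter polydisc finitely many times by arbitrarily small amounts, as the definition allows.

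Put $S=K\cup[r,R+1]$. By Mergelyan's theorem, choose a polynomial $p$ close to $z$ on $K$ and close to $r$ on the segment. Choose a small $\eta$ with $p(S_{4\eta})\subset\mathbb D$. By induction there is a map $G$, defined for $z\in\mathbb D_{R+2}$, that approximates $F_{j-1}(p(z),u,v)$ over $\overline{S_{3\eta}}$. If the approximation is close enough, then over $S_{3\eta}$ the map $G$ takes values in $O$ and is injective in $v$.

The compact sets $K$ and $\overline{\mathbb D}_R\setminus S_\eta$ are disjoint, and their union has connected complement. Runge's theorem with parameters gives polynomials $b_k(z,u)$ tending to $c_j$ over the first set and to $0$ over the second. Set
$$A=\mathbb D_R\setminus\overline{S_\eta},\qquad B=\mathbb D_R\cap S_{2\eta},\qquad G_k=\Phi^j_{b_k}\circ G\ \text{ over }B.$$
The map $G_k$ is defined however large $b_k$ becomes, and $G_k\to G$ over $A\cap B$.

Lemma 4 glues $G$ and $G_k$ into maps over $\mathbb D_R$. Over $K$ these converge to $\Phi^j_{c_j}\circ G$. By the choice of $p$ and $G$, this limit is as close to $F_j$ as we wish. ∎

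**Proposition 6.** *Let $f$ be holomorphic near $\overline{\mathbb D}$ with $f(\partial\mathbb D)\subset W$, and let $F$ be a thickening. Then $F|_{\mathbb D\times\mathbb B}$ is extendable for a sufficiently small $\mathbb B$.*

*Proof.* Divide $\partial\mathbb D$ into short closed arcs $I_i$. Choose round discs $U_i\supset I_i$, points $x_i\in W$ and a polydisc $\mathbb B$ such that $F(U_i\times\mathbb B)\subset O_{x_i}$. By Lemma 5, $F$ is extendable on each $U_i\times\mathbb B$. These choices do not depend on $R$.

Given $R>1$, let $S$ be the union of $\overline{\mathbb D}$ and the radial segments from the endpoints of the arcs out to radius $R+1$. Let $S^i$ be the union of $I_i$ and its two adjacent segments. Choose a polynomial $p$ close to $z$ on $\overline{\mathbb D}$ and close to $z/|z|$ on the segments. For small $\eta$, the map $F'(z,w)=F(p(z),w)$ is defined and injective in $w$ over $S_{3\eta}$, and $p(S^i_{3\eta})\subset U_i$. So $F'$ is extendable over each $S^i_{3\eta}$.

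Put $A=\mathbb D_R\cap S_{2\eta}$ and $B=\mathbb D_R\setminus\overline{S_\eta}$. The segments separate $B$ into disjoint open sets $B_i$, with $A\cap B_i\subset S^i_{2\eta}$. After an arbitrarily small shrinking of the polydisc, extendability gives maps over each $B_i$ that converge to $F'$ over $A\cap B_i$.

Lemma 4 glues them to $F'$. The resulting maps over $\mathbb D_R$ converge to $F'$ over $\overline{\mathbb D}$, where $F'$ is as close to $F$ as we wish. ∎

## 6. Proof of the theorem

We first show how to move the boundary of a disc into $W$.

**Moving the boundary into $\mathcal U$.** The function
$$\rho=\log\frac{|x_0|^2+\dots+|x_4|^2}{|x_3|^2+|x_4|^2}$$
is a smooth exhaustion of $X\setminus C$. On the kernel of the differential of $[x_3:x_4]:X\setminus C\to\mathbb P^1$, its Levi form is the Fubini–Study form. That kernel has dimension at least two, so (T1) applies to $X\setminus C$. Since $X\setminus\mathcal U$ is compact in $X\setminus C$, a proper disc in $X\setminus C$ maps all circles close to its boundary into $\mathcal U$.

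**General position.** Let $F$ be a thickening of a disc $f$. The parameter $w$ has real dimension six. The set $F^{-1}(C)$ has real dimension at most four, so $F(\cdot,w)$ avoids $C$ for almost every $w$.

Suppose instead that $f(\partial\mathbb D)\subset\mathcal U$. The map $(z,w)\mapsto F(z,zw)$ is a submersion on $\partial\mathbb D\times\mathbb B$. The preimages of the exceptional submanifolds in Proposition 3 have real dimension at most five. So for almost every small $w$, the disc $z\mapsto F(z,zw)$ has its boundary in $W$. It has the same centre as $f$.

**Proof of (a).** Let $f$ be holomorphic near $\overline{\mathbb D}_r$. On a slightly larger disc, perturb it to avoid $C$, and approximate it by a proper disc in $X\setminus C$. Restrict to a disc of radius greater than $r$ whose boundary maps into $\mathcal U$. Then perturb the boundary into $W$.

Proposition 6, after rescaling, now shows that $f$ is a uniform limit on $\overline{\mathbb D}_r$ of holomorphic maps $\mathbb D_R\to X$, for any $R$.

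Given $\epsilon>0$, iterate this starting from $f_0=f$. We obtain maps $f_k$, holomorphic near $\overline{\mathbb D}_{r+k}$, with
$$\operatorname{dist}(f_{k+1},f_k)<2^{-k-1}\epsilon\quad\text{on }\overline{\mathbb D}_{r+k}.$$
They converge to an entire curve within $\epsilon$ of $f$ on $\overline{\mathbb D}_r$. This proves (a).

**Proof of (b).** The space of holomorphic maps $\mathbb C\to X$ is completely metrizable. For a nonempty open set $O\subset X$, the maps whose image meets $O$ form an open subset. We show that this subset is dense.

Given an entire curve $f$ and $r>0$, extend $f|_{\overline{\mathbb D}_r}$ continuously to $S=\overline{\mathbb D}_r\cup[r,r+1]$ by a path ending in $O$. By (T2), approximate this extension by a holomorphic map $g$ on some $S_\eta$, which is a star-shaped domain. Let $h:S_\eta\to\mathbb D$ be a Riemann map. Approximate $g\circ h^{-1}$ by an entire curve using (a), and approximate $h$ on $S$ by a polynomial. The composition is an entire curve that is close to $f$ on $\overline{\mathbb D}_r$ and meets $O$.

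Baire's theorem, applied to a countable basis of open sets, gives an entire curve with dense image. The pseudodistance $d_X$ is continuous and vanishes between any two points of that image. Hence $d_X\equiv0$.

**Proof of (c).** Every $x\in X$ is the centre of a disc with boundary in $\mathcal U$. For $x\in C$ take a small disc, and otherwise use (T1). Perturb the boundary into $W$, keeping the centre.

By Proposition 6 there are a thickening $F$, a fixed polydisc $\mathbb B$, and holomorphic maps $G_k:\mathbb D_k\times\mathbb B\to X$ converging to $F$ near $(0,0)$. We may assume $f'(0)\ne0$, since this holds for almost every perturbation $F(z,zw)$.

Choose a two-dimensional linear subspace of parameters whose image under $d_wF(0,0)$ is complementary to $f'(0)$. Restrict $F$ and the $G_k$ to a small bidisc in this subspace. Then $F$ is locally biholomorphic at $(0,0)$. So there are points $(z_k,w_k)\to(0,0)$ with $G_k(z_k,w_k)=x$, at which the Jacobians of the $G_k$ converge to a nonzero limit.

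For a fixed small $c>0$ and large $k$, define $\varphi_k:\mathbb D\times\mathbb D^2\to X$ by
$$\varphi_k(\zeta,\omega)=G_k\big(z_k+\tfrac k2\zeta,\ w_k+c\,\omega\big).$$
Then $\varphi_k(0)=x$ and $|\mathrm{Jac}\,\varphi_k(0)|\to\infty$. Therefore $\Psi_X(x)=0$. ∎
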